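\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\CC}{\mathcal{C}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\parent}{par}

\begin{document}

\title{Statistical stability under round-off, convergence to equilibrium and Lanford's problem for expanding maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider an expanding circle map iterated with deterministic round-off on a grid of $N$ points. Lanford asked whether the computation typically reproduces the physical measure at times $\log N\ll m\ll\sqrt N$. We prove that for a prevalent $C^2$ map it does, with an error which is a negative power of $N$, at all times $C\log N\leq m\leq N^{1/2-\varepsilon}$. Moreover, most computed orbits do not repeat a point before time $N^{1/2-\varepsilon}$. For prevalent $C^r$ maps we reach the time $N^{1/r-\varepsilon}$, and for prevalent $C^\infty$ maps any prescribed time $N^{o(1)}$. The proof combines a relation between convergence to equilibrium and statistical stability with an estimate on the returns of a computed orbit near its own past.
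\end{abstract}

\section{Introduction}

When a chaotic system is simulated, what is actually iterated is a map of a finite set. Individual orbits are lost after a number of steps proportional to the number of digits, yet the statistics of the simulation are trusted for much longer. Whether this trust is justified is a question of statistical stability. For expanding maps, stability is well understood under smooth perturbations and under independent noise (see e.g.\ \cite{Ke}, \cite{BY}, \cite{Ba}), and also for schemes such as Ulam's, which replace the map by a Markov chain (see \cite{GLN} and its references). Round-off is of none of these kinds. The same error is committed each time a point is visited, and the invariant measures of the rounded map are carried by periodic orbits.

Let $\T=\mathbb R/\mathbb Z$. For $r\in\{2,3,\dots,\infty\}$ let $\mathcal E^r$ be the set of $C^r$ maps $f:\T\to\T$, of a given degree, such that $|f'|>1$. Each of them has a unique absolutely continuous invariant probability $\mu_f$, its physical measure. Let $E_N=(N^{-1}\mathbb Z)/\mathbb Z$, and let $\pi_N:\T\to E_N$ send the cell $[x-\frac1{2N},x+\frac1{2N})$ to $x$. The rounded map, and the distribution obtained after $m$ steps from a uniformly chosen grid point, are
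\begin{equation*}
f_N=\pi_N\circ f|_{E_N},\qquad \mu_{N,m}=\frac1N\sum_{x\in E_N}\delta_{f_N^m(x)} .
\end{equation*}
In \cite{La}, Lanford proposed to study the limit in which
\begin{equation}\label{lanford}
\log N\ll m\ll\sqrt N .
\end{equation}
The first condition means that the computed orbit has long since left the true one. The second comes from the birthday problem: an orbit of a random map of $N$ points closes after about $\sqrt N$ steps. He also suggested the more cautious upper limit $\log m\ll\log N$. The expected answer, that $\mu_{N,m}\to\mu_f$ for a typical $f$, is known as Lanford's conjecture (see \cite{Gu1}, \cite{GM1}, \cite{GM2}). Some maps must be excluded: for the doubling map and $N=2^k$ one has $\mu_{N,m}=\delta_0$ for all $m\geq k$.

The rigorous results we know for generic expanding maps concern short times. Flockermann \cite{Fl} and Guih\'eneuf \cite{Gu1}, \cite{Gu2} studied the preimages of grid points under a fixed number of iterates. Guih\'eneuf and Monge \cite{GM1} found the asymptotics of the distance between $\mu_{N,m}$ and the $m$-th image of the Lebesgue measure under $f$, for fixed $m$, and they investigated longer times numerically in \cite{GM2}. A direct comparison with true orbits works only up to a small multiple of $\log N$. In other directions, G\'ora and Boyarsky \cite{GB} obtain absolutely continuous limits assuming that there are cycles of length proportional to $N$, the square root law for cycle lengths is supported by heuristics and experiments (\cite{GOY}, \cite{La}), and quantitative results hold for rounded Diophantine circle diffeomorphisms \cite{GS}. To our knowledge, convergence for typical smooth expanding maps was not known in any part of the range (\ref{lanford}).

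We start from the principle, formulated in general terms by Galatolo \cite{Ga}, that a speed of convergence to equilibrium gives a quantitative statement of statistical stability. Since the system forgets its past, the effect of a perturbation needs to be controlled only during the time this takes. For us that time is $O(\log N)$, and the perturbation is the difference between deterministic round-off and independent noise.

By ``typical'' we mean prevalent, which is the usual substitute for ``Lebesgue almost every'' in function spaces \cite{HSY}. A subset of $\mathcal E^r$ is \emph{prevalent} if its complement in $\mathcal E^r$ lies in a Borel set $\mathcal B$ with the following property: for some compactly supported probability $\nu$ on $C^r(\T,\mathbb R)$ one has $\nu\{\xi:f_0+\xi\in\mathcal B\}=0$ for every $C^r$ map $f_0$. Prevalent sets are dense, and countable intersections of them are prevalent. We compare measures by the discrepancy
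\begin{equation*}
\Delta(\mu,\mu')=\sup\{|\mu(I)-\mu'(I)|: I\subset\T\text{ an arc}\}.
\end{equation*}

\medskip
\noindent\textbf{Main results.} The argument has four parts.

\begin{description}
\item[a)] A stability estimate, deduced from convergence to equilibrium, for a Markov chain in which the map is perturbed anew before each rounding (Sections \ref{sec:conv} and \ref{sec:pert}).

\item[b)] A general statement transferring this estimate to a single rounded map, provided that computed orbits end their run away from points already visited (Section \ref{sec:dist}).

\item[c)] An inequality for orbits which return many times near their past, which allows us to reach the exponent $1/2$ (Section \ref{sec:ret}).

\item[d)] The application to prevalent expanding maps (Section \ref{sec:app}).
\end{description}

\noindent We describe these parts in turn.

a) We add to the map a sum of bumps of width $h$, with independent heights of size $a$ slightly larger than $1/N$. If the heights were drawn again at each step, we would have a Markov chain. We show that this chain is close to the physical measure after $O(\log N)$ steps, from any starting point.

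b) The heights are in fact drawn only once. We reveal them along a few orbits, when they are first needed. An orbit then moves like the chain whenever it is at distance at least $2h$ from all earlier points. For $m\ll h^{-1/2}$ it is likely to be so at every step, and this is enough for the smooth case.

\begin{theorem}\label{thm:smooth}
Let $m_N\geq1$ satisfy $\log m_N=o(\log N)$. For a prevalent $f\in\mathcal E^\infty$ there is $C>0$ such that, for all large $N$,
\begin{equation*}
\Delta(\mu_{N,m},\mu_f)\leq\frac{C}{\log N}\qquad\text{whenever }\ C\log N\leq m\leq m_N .
\end{equation*}
\end{theorem}

c) A $C^2$ perturbation must have $h\gtrsim N^{-1/2}$, so the previous argument stops at $m\approx N^{1/4}$. Later on an orbit returns many times to bumps it has already used. Its steps there need not be random, and they could conceivably keep it trapped. We show that returns are organized in clusters of bounded size, and that the randomness lost while following an earlier piece of orbit is paid for by the small probability of following it. This works almost up to the time $1/h$.

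d) The outcome is our main result.

\begin{theorem}\label{thm:main}
Let $2\leq r<\infty$. A prevalent $f\in\mathcal E^r$ has the following property. For every $\varepsilon\in(0,1/r)$ there are $c,C>0$ such that, for all large $N$:
\begin{enumerate}
\item $\Delta(\mu_{N,m},\mu_f)\leq N^{-c}$ whenever $C\log N\leq m\leq N^{1/r-\varepsilon}$;
\item for all but at most $N^{1-c}$ points $x\in E_N$, the points $f_N^t(x)$, $0\leq t\leq N^{1/r-\varepsilon}$, are distinct.
\end{enumerate}
\end{theorem}

The same conclusion follows for time averages along most computed orbits.

\begin{corollary}\label{cor:avg}
Let $f$ be as in Theorem \ref{thm:smooth} or Theorem \ref{thm:main}. Let $m=m(N)$ be in the range of that theorem, with $m/\log N\to\infty$. Then for every continuous $\varphi:\T\to\mathbb R$
\begin{equation*}
\lim_{N\to\infty}\frac1N\sum_{x\in E_N}\Big|\frac1m\sum_{t<m}\varphi(f_N^t(x))-\int\varphi\,d\mu_f\Big|=0 .
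\end{equation*}
\end{corollary}

Thus, for prevalent maps, the cautious form of the conjecture holds in every class $C^r$, $2\leq r\leq\infty$ (for $r=\infty$ the prevalent set depends on the sequence of times). In class $C^2$ the conjecture holds in the range (\ref{lanford}) up to a factor $N^\varepsilon$. We do not cover the remaining window between $N^{1/2-o(1)}$ and $\sqrt N$. For maps which are generic in the sense of Baire we obtain convergence only along a subsequence of grids (Remark \ref{rem:baire}).

Some other ingredients have earlier sources. Revealing values along an orbit is the standard method for random mappings (see \cite{FO} for their statistics). Independent perturbations along trajectories, with close returns as the main obstacle, are central in the work of Kaloshin and Hunt on prevalence \cite{KH}. The interpretation of $1/|f'|$ as the probability that a grid point has a preimage in a given branch underlies \cite{Fl} and \cite{Gu2}.

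\section{Convergence to equilibrium and quantitative stability}\label{sec:conv}

We write $\|\cdot\|$ for the total variation norm of a signed measure, and we identify absolutely continuous measures with their densities. The next lemma is the finite time form of the perturbation argument of \cite[Section 2]{Ga}.

\begin{lemma}\label{lem:tel}
Let $\LL_0,\LL_1$ be Markov operators and $\nu,\mu$ probability measures. If $\|(\LL_1-\LL_0)\LL_1^k\nu\|\leq\epsilon$ for $0\leq k<t$, then
\begin{equation*}
\|\LL_1^t\nu-\mu\|\leq\|\LL_0^t\nu-\mu\|+t\epsilon .
\end{equation*}
\end{lemma}

\begin{proof}
We have $\LL_1^t-\LL_0^t=\sum_{k<t}\LL_0^{t-1-k}(\LL_1-\LL_0)\LL_1^k$, and $\LL_0$ does not increase the norm.
\end{proof}

Fix $1<\lambda\leq\Lambda$. Let $\CC$ be the convex set of $C^2$ circle maps $g$ of the given degree with
\begin{equation*}
\lambda\leq|g'|\leq\Lambda,\qquad |g''|\leq\Lambda .
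\end{equation*}
All constants below are uniform in $g\in\CC$. We denote by $\LL_g$ the transfer operator of $g$ and by $\Var$ the variation of a function on $\T$.

\begin{lemma}\label{lem:std}
There are $C>0$ and $\theta<1$ such that, for $f,g\in\CC$ and every probability density $u$ of bounded variation:
\begin{enumerate}
\item $\Var\LL_gu\leq\lambda^{-1}\Var u+C$, and $\Var\mu_g\leq C$;
\item $\|\LL_g^tu-\mu_g\|\leq C\theta^t(1+\Var u)$;
\item $\|(\LL_f-\LL_g)u\|\leq C\|f-g\|_{C^1}(1+\Var u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
These facts are classical. The first is the Lasota--Yorke inequality, which has no boundary terms on the circle.

For the second, cut the circle at a fixed point, so that $g$ has full branches. The cone method (\cite{Li}, \cite{Ba}) gives exponential convergence for densities with Lipschitz logarithm, with constants depending only on $\lambda$, $\Lambda$ and the Lipschitz constant. A general $u$ is within $\lambda^{-k}\Var u$ of the function obtained by averaging it on the branches of $g^k$. By bounded distortion, $\LL_g^k$ maps the latter to a density whose logarithm has bounded Lipschitz constant. Take $k=\lfloor t/2\rfloor$.

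For the third, put $v=f-g$ and $g_s=g+sv$. For smooth $\varphi$,
\begin{equation*}
\Big|\frac{d}{ds}\int(\varphi\circ g_s)\,u\Big|=\Big|\int(\varphi\circ g_s)'\,\frac{vu}{g_s'}\Big|\leq\|\varphi\|_\infty\Var\frac{vu}{g_s'} ,
\end{equation*}
and the last variation is at most $C\|v\|_{C^1}(1+\Var u)$.
\end{proof}

Lemma \ref{lem:tel}, applied with $\LL_0=\LL_g$, $\LL_1=\LL_f$ and $\nu=\mu_f$, gives for every $t$
\begin{equation}\label{stab}
\|\mu_f-\mu_g\|\leq C\theta^t+Ct\|f-g\|_{C^1}.
\end{equation}

\section{Perturbations we consider}\label{sec:pert}

Fix a smooth $\psi:\mathbb R\to[0,1]$ which vanishes outside $(-1,1)$ and satisfies $\sum_k\psi(x-k)=1$. When $1/h\geq4$ is an integer, the functions $\psi_k(x)=\psi(x/h-k)$, $k\in\mathbb Z/h^{-1}\mathbb Z$, define a partition of unity on $\T$. Given $g\in\CC$ and $a>0$, set
\begin{equation*}
f_\omega=g+a\sum_k\omega_k\psi_k,\qquad F=(f_\omega)_N ,
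\end{equation*}
where the $\omega_k$ are independent and uniform in $[-1,1]$. The value $F(x)$ depends on at most two of the $\omega_k$. Points at distance at least $2h$ use disjoint sets of variables.

Fix $\eta\in(0,1/4]$. Until the end of Section \ref{sec:ret} we assume:
\begin{description}
\item[P1] $f_\omega\in\CC$ for every $\omega$;
\item[P2] $N^{\eta-1}\leq a\leq h^2$ and $a\leq hN^{-\eta}$.
\end{description}
We always take $N$ sufficiently large, in a way which does not depend on $g,a,h$. Put
\begin{equation*}
\kappa=\frac1{Na}+\frac ah\leq2N^{-\eta},\qquad n=\lceil C_*\log N\rceil ,
\end{equation*}
where $C_*$ is chosen so that $\lambda^{-n/4}\leq1/N$ and $\theta^{n/4}\leq1/N$. Note that $\|f_\omega-g\|_{C^1}\leq Ca/h$.

\subsection{The associated Markov chain}

We call \emph{the chain} the Markov chain on $E_N$ with kernel
\begin{equation*}
p(x,x')=\PP(F(x)=x').
\end{equation*}
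We will repeatedly use the following observation. Given $z\in\T$, choose $k$ with $\psi_k(z)\geq1/2$ and condition on all variables except $\omega_k$. Then $f_\omega(z)$ is uniform on an arc of length at least $a$. In particular $p(x,x')\leq1/(Na)$.

\begin{proposition}\label{prop:chain}
For $x\in E_N$, $n\leq t\leq2n$ and every $\omega$,
\begin{equation*}
\Delta(p^t(x,\cdot),\mu_g)\leq C\kappa\log N,\qquad\Delta(\mu_{f_\omega},\mu_g)\leq C\kappa\log N .
\end{equation*}
\end{proposition}

\begin{proof}
The second bound is (\ref{stab}) with $t=n$. For the first, let $\KK$ be the Markov operator on $\T$ which sends $\delta_z$ to the law of $f_\omega(z)$. Let $\tilde\KK$ send $\delta_z$ to the law of $f_\omega(\pi_Nz)$. Then $p^t(x,\cdot)$ is the image of $\tilde\KK^t\delta_x$ under $\pi_N$.

Condition as above. The points $f_\omega(z)$ and $f_\omega(\pi_Nz)$ become uniform on arcs of length at least $a/2$, whose endpoints differ by at most $\Lambda/N$. Hence $\|(\tilde\KK-\KK)\delta_z\|\leq C/(Na)$, and Lemma \ref{lem:tel} gives $\|\tilde\KK^t\delta_x-\KK^t\delta_x\|\leq Ct\kappa$.

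The measure $\KK\delta_x$ has a density of variation at most $C/a$. On densities, $\KK$ is the average of the operators $\LL_{f_\omega}$. By item 1 of Lemma \ref{lem:std}, $\KK^s\delta_x$ therefore has variation at most $C$ for all $s\geq t/2$. We apply Lemma \ref{lem:tel} to the last $\lfloor t/2\rfloor$ steps, with $\LL_0=\LL_g$ and $\LL_1=\KK$. Items 2 and 3 of Lemma \ref{lem:std} give
\begin{equation*}
\|\KK^t\delta_x-\mu_g\|\leq C\theta^{n/4}+Cta/h .
\end{equation*}
Finally, $\mu_g$ has a bounded density, so rounding changes its value on an arc by at most $C/N$.
\end{proof}

\subsection{Paths and their shadows}

Let $\Gamma_t$ be the finite set of orbit segments $y=(y_0,\dots,y_t)$ of $g$ with $y_t\in E_N$. We give them the weights
\begin{equation*}
w(y)=\frac1N\prod_{s<t}\frac1{|g'(y_s)|}.
\end{equation*}

\begin{lemma}\label{lem:dist}
Let $I$ be an arc, $z\in\T$ and $j\geq0$. Then
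\begin{equation}\label{D1}
\sum_{x\in I,\ g^j(x)=z}\frac1{|(g^j)'(x)|}\leq C(|I|+\lambda^{-j}).
\end{equation}
If $\sigma\geq1/N$, then
\begin{align}
\sum_{y\in\Gamma_t,\ |y_s-z|\leq\sigma}w(y)&\leq C\sigma\qquad(0\leq s\leq t),\label{D2}\\
\sum_{y\in\Gamma_t,\ |y_s-y_t|\leq\sigma}w(y)&\leq C\sigma\qquad(0\leq s<t).\label{D3}
\end{align}
\end{lemma}

\begin{proof}
Pull back by $g^j$ the half circle centered at $z$. Its components are disjoint and have length at most $\lambda^{-j}$. By bounded distortion their lengths are comparable to the terms in (\ref{D1}), which proves that inequality.

Using (\ref{D1}) with $I=\T$ to sum over $y_0,\dots,y_{s-1}$, we reduce the other two inequalities to $s=0$. For (\ref{D2}), pull back the cells of the grid by $g^t$. We obtain disjoint arcs of length at most $1/N$, and the arc containing $y_0$ has length comparable to $w(y)$.

For (\ref{D3}), let $\chi$ be an inverse branch of $g^t$ over $[0,1)$. The derivative of $x-\chi(x)$ lies between $1-\lambda^{-1}$ and $2$. Hence at most $C\sigma N$ grid points $x$ are within $\sigma$ of $\chi(x)$. We conclude because $\sum_\chi\sup|\chi'|\leq C$.
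\end{proof}

A \emph{path} is a sequence $u=(u_0,\dots,u_t)$ in $E_N$ with $|u_{s+1}-g(u_s)|\leq2a$. Orbits of $F$ and trajectories of the chain are paths. The \emph{shadow} of $u$ is the element $y\in\Gamma_t$ defined backwards: $y_t=u_t$, and $y_s$ is the preimage of $y_{s+1}$ closest to $u_s$. By induction,
\begin{equation}\label{shadow}
|y_s-u_s|\leq C_0a,\qquad C_0=2/(\lambda-1).
\end{equation}

The next lemma says that a random step costs a factor $1/|g'|$, and that a step which is not random costs a factor at most $1$.

\begin{lemma}\label{lem:tube}
Let $y\in\Gamma_t$ with $t\leq(\log N)^2$, and let $D\subset\{0,\dots,t-1\}$. Let $q(x,x')$ be the probability that $F(x)=x'$ under an arbitrary law for $\omega$. Put $q_s=p$ for $s\in D$ and $q_s=q$ otherwise. Then
\begin{equation*}
\sum_{u\text{ with shadow }y}\ \prod_{s<t}q_s(u_s,u_{s+1})\leq2\prod_{s\in D}\frac1{|g'(y_s)|}.
\end{equation*}
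\end{lemma}

\begin{proof}
Let $I_s$ be the closed arc of radius $C_0a$ centered at $y_s$, and let $x'\in E_N$. We claim that
\begin{equation}\label{column}
\sum_{x\in I_s\cap E_N}q(x,x')\leq1,\qquad\sum_{x\in I_s\cap E_N}p(x,x')\leq\frac{1+C\kappa}{|g'(y_s)|}.
\end{equation}
Since $|f_\omega'|>1$, distinct grid points of $I_s$ have images more than $1/N$ apart. So $F$ is injective on $I_s\cap E_N$ for every $\omega$, which gives the first bound.

For the second, choose $k$ with $b=\psi_k(y_s)\geq1/2$. Then $\psi_k=b(1+O(\kappa))$ on $I_s$. Condition on the other variables and let $\tilde f=f_\omega-a\omega_k\psi_k$, so that $|\tilde f'|=|g'(y_s)|(1+O(\kappa))$ on $I_s$. The conditional probability that $F(x)=x'$ is at most $(1+C\kappa)/(2Nab)$. It vanishes unless $|\tilde f(x)-x'|\leq ab(1+C\kappa)$. At most $2Nab(1+C\kappa)/|g'(y_s)|$ grid points of $I_s$ satisfy this condition. This proves (\ref{column}).

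Now sum successively over $u_0\in I_0$, $u_1\in I_1$, and so on. The point $u_t=y_t$ is fixed, and $(1+C\kappa)^t\leq2$.
\end{proof}

\begin{lemma}\label{lem:flat}
For $t\geq n$ we have $p^t(x,x')\leq C/N$. If the chain $X_t$ starts from the uniform distribution, then for all $s<t$ and $x'\in E_N$
\begin{equation*}
\PP(X_s=x')\leq C/N,\qquad\PP(|X_t-X_s|<2h)\leq Ch .
\end{equation*}
\end{lemma}

\begin{proof}
It suffices to prove the first bound for $t=n$. The first step has probabilities at most $1/(Na)$ and ends within $2a$ of $g(x)$. The shadow of the remaining path starts within $(C_0+2)a$ of $g(x)$ and ends at $x'$. Lemma \ref{lem:tube} and (\ref{D1}) give
\begin{equation*}
p^n(x,x')\leq\frac C{Na}(a+\lambda^{1-n})\leq\frac CN .
\end{equation*}
The second bound follows from the first when $s\geq n$, and from Lemma \ref{lem:tube} and (\ref{D1}) when $s<n$. The third follows from the first when $t-s\geq n$. When $t-s<n$, the shadow of $(X_s,\dots,X_t)$ equals a given $y$ with probability at most $Cw(y)$, and we apply (\ref{D3}) with $\sigma=3h$.
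\end{proof}

\section{Distance between the rounded map and the chain, and a general statement}\label{sec:dist}

Fix integers $m\geq n$ and $\ell\geq(\log N)^4$. We explore $\ell$ orbits of the same map $F$, one after the other. Their starting points are uniform in $E_N$ and independent of each other and of $\omega$.

The \emph{indices} are the pairs $\alpha=(i,t)$ with $1\leq i\leq\ell$ and $0\leq t<m$, in lexicographic order, and $x_{(i,t)}=F^t(x_{(i,0)})$. We allow a stopping rule, depending on the points seen so far. If it applies at $(i,t)$, we call this a \emph{stopping index} and pass to the next orbit; the later indices of orbit $i$ are then not \emph{visited}. At every other visited index $\alpha$ we reveal the variables $\omega_k$ with $\psi_k(x_\alpha)\neq0$, which determine the next point. Given everything seen up to any moment, the variables not yet revealed are still independent and uniform.

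We split the times $0,\dots,m-1$ into intervals of between $n$ and $2n$ consecutive times. This divides the indices of each orbit into \emph{blocks}.

\begin{definition}
A visited index $\alpha$ is \emph{fresh} if $|x_\alpha-x_\beta|\geq2h$ for every earlier visited index $\beta$. Otherwise its \emph{parent} $\parent(\alpha)$ is the earliest visited $\beta$ with $|x_\alpha-x_\beta|<2h$. An orbit is \emph{bad} if it has a stopping index, or if its last block contains an index which is not fresh.
\end{definition}

A step from a fresh index uses only new variables, so its conditional law is given by $p$. By Proposition \ref{prop:chain}, one block of such steps is enough to reach equilibrium, whatever happened before.

\begin{proposition}\label{prop:gen}
Suppose that, with probability at least $1-N^{-4}$, at most $\zeta\ell$ orbits are bad. Then, with probability at least $1-2N^{-4}$, the measure $\mu_{N,m}$ of the map $f_\omega$ satisfies
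\begin{equation*}
\Delta(\mu_{N,m},\mu_{f_\omega})\leq\zeta+2\ell^{-1/4}+C\kappa\log N .
\end{equation*}
\end{proposition}

\begin{proof}
Let $n'$ be the length of the last block. For each $i$ we construct a trajectory of the chain with $n'$ steps. It starts at $x_\alpha$, where $\alpha$ is the first index of the last block of orbit $i$, or at $0$ if $\alpha$ is not visited. It follows the orbit as long as the current index is visited, fresh and not a stopping index. From then on it moves according to $p$, using independent auxiliary randomness. Call its endpoint $\tilde x_i$. If orbit $i$ is not bad, then $\tilde x_i=F^m(x_{(i,0)})$.

Given the exploration and the auxiliary randomness of the first $i-1$ orbits, the law of $\tilde x_i$ is a mixture of the measures $p^{n'}(x,\cdot)$. Let $I$ be an arc. By Proposition \ref{prop:chain} and Azuma's inequality,
\begin{equation*}
\Big|\frac1\ell\sum_i1_I(\tilde x_i)-\mu_g(I)\Big|\leq C\kappa\log N+\ell^{-1/4}
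\end{equation*}
except with probability $2e^{-\sqrt\ell/2}$. On the other hand, given $\omega$, the points $F^m(x_{(i,0)})$ are independent with law $\mu_{N,m}$. By Hoeffding's inequality,
\begin{equation*}
\Big|\frac1\ell\sum_i1_I(F^m(x_{(i,0)}))-\mu_{N,m}(I)\Big|\leq\ell^{-1/4}
\end{equation*}
except with probability $2e^{-2\sqrt\ell}$. The two averages differ by at most the proportion of bad orbits.

Up to an error $C/N$, it suffices to consider the $O(N^2)$ arcs with endpoints on the grid. Since $\sqrt\ell\geq(\log N)^2$, a union bound applies. The second estimate of Proposition \ref{prop:chain} allows us to replace $\mu_g$ by $\mu_{f_\omega}$.
\end{proof}

For moderate times the hypothesis is easy to check.

\begin{proposition}\label{prop:short}
With no stopping rule, the hypothesis of Proposition \ref{prop:gen} holds with $\zeta=C\ell m^2h+\ell^{-1/4}$.
\end{proposition}

\begin{proof}
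Condition on the exploration of the first $i-1$ orbits. Up to its first index which is not fresh, orbit $i$ can be coupled with the chain started from the uniform distribution. If the orbit is bad, then before time $m$ this chain comes within $2h$ of its own past or of one of at most $\ell m$ given points. By Lemma \ref{lem:flat} this has probability at most $C\ell m^2h$. Azuma's inequality concludes the proof.
\end{proof}

\section{An inequality for returning orbits}\label{sec:ret}

We now replace the condition that $m^2h$ is small by the condition that $mh$ is small. Set
\begin{equation*}
\ell=\lceil N^\eta\rceil,\qquad T=\ell m,\qquad H=hN^\eta,\qquad\rho=hN^{2\eta},\qquad\delta=T\rho ,
\end{equation*}
and assume, in addition to P1 and P2,
\begin{description}
\item[P3] $\delta\leq N^{-4\eta}$.
\end{description}
In particular $\rho\leq N^{-4\eta}$ and $T\leq N$. We stop an orbit at the first index $\alpha$ for which there is an earlier visited index $\beta$, called the \emph{partner} of $\alpha$, of one of the following two kinds:
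\begin{description}
\item[S1] $\beta$ is in the same orbit, at most $(\log N)^2$ steps before $\alpha$, and $|x_\alpha-x_\beta|\leq\rho$;
\item[S2] $|x_\alpha-x_\beta|\leq(2C_0+1)a$.
\end{description}
If there are several such $\beta$ we take the earliest. The aim of the section is the following estimate.

\begin{proposition}\label{prop:long}
Let $R=\lceil6/\eta\rceil$. Under P1, P2 and P3, with probability at least $1-N^{-4}$ fewer than $R$ orbits are bad.
\end{proposition}

\subsection{The probability of a closed set of indices}

The \emph{intervals} of a set $S$ of indices are its maximal subsets of consecutive indices in one orbit. An index is \emph{final} if it is the last one of its interval.

\begin{definition}
A set $S$ is \emph{closed}, for a given outcome of the exploration, if:
\begin{enumerate}
\item all its indices are visited, and it contains the parent of each of its indices which is not fresh;
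\item each of its intervals begins either at the beginning of an orbit, or just after a block which consists of fresh indices and is disjoint from $S$.
\end{enumerate}
\end{definition}

We only consider sets meeting at most $B$ blocks, where $B$ does not depend on $N$. Such a set has at most $L=2nB$ elements, and $L+2n\leq(\log N)^2$. From now on, $N^{o(1)}$ stands for a factor bounded by a power of $\log N$, whose exponent may depend on $B$.

The points explored on an interval of a closed set form a path. Its shadow will be called the shadow of the interval. An index which is not final is not a stopping index. Therefore S1, S2 and (\ref{shadow}) imply:
\begin{align}
&\text{non-final points of one shadow are more than $\rho/2$ apart;}\label{sep1}\\
&\text{non-final points of two different shadows are more than $a$ apart.}\label{sep2}
\end{align}

Given a finite set $V\subset\T$ and $y\in\Gamma_t$, we call $s\in\{0,\dots,t\}$ a \emph{contact time} if $\dist(y_s,V)\leq H$. We remove the contact times from the weight of $y$, and define
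\begin{equation*}
w_V(y)=\frac1N\prod_{s<t,\ \dist(y_s,V)>H}\frac1{|g'(y_s)|}.
\end{equation*}
The important feature of the next inequality is that the intervals may be listed in any order, not necessarily the one in which they were explored.

\begin{proposition}\label{prop:closed}
Let $S$ be a fixed set of indices meeting at most $B$ blocks, and let $J_1,\dots,J_k$ be its intervals in any order. Let $y^i\in\Gamma_{|J_i|-1}$, and let $V_i$ be the set of all points of $y^1,\dots,y^{i-1}$. Then
\begin{equation*}
\PP(S\text{ is closed and }J_i\text{ has shadow }y^i\text{ for each }i)\leq C^B\prod_{i=1}^kw_{V_i}(y^i).
\end{equation*}
\end{proposition}

\begin{proof}
We may assume that the event has positive probability, so that (\ref{sep1}) holds. For $\alpha\in S$ write $y_\alpha$ for the corresponding point of $y^1,\dots,y^k$. Call $\alpha$ a \emph{leader} if $|y_\alpha-y_\beta|\geq3h$ for all earlier $\beta\in S$. Let $D$ be the set of leaders which are not final. This set is deterministic. On our event every leader is fresh, because otherwise its parent would be in $S$ and the two shadow points would be less than $2h+2C_0a\leq3h$ apart.

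We first show that the probability is at most
\begin{equation}\label{leaders}
\Big(\frac CN\Big)^k\prod_{\alpha\in D}\frac1{|g'(y_\alpha)|}.
\end{equation}
Consider an interval $J$, with prescribed shadow $y\in\Gamma_t$, which does not begin an orbit. Let $n'$ be the length of the preceding block. Condition on everything seen on arrival at the first index of this block, and let $u_{-n'}$ be the point reached there. Let $q(x,x')$ be the conditional probability that $F(x)=x'$.

Suppose that the exploration can follow the path $u_{-n'},\dots,u_0,\dots,u_t$ through the block and $J$. By S1, the points $u_{-n'},\dots,u_{t-1}$ are more than $\rho\geq2h$ apart. The events $F(u_s)=u_{s+1}$ thus involve disjoint sets of variables, and the path has conditional probability at most $\prod_sq(u_s,u_{s+1})$. If the index of $u_s$ is fresh, its variables had not been revealed at the time of the conditioning, and so $q(u_s,\cdot)=p(u_s,\cdot)$.

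We require freshness on the preceding block and on $D\cap J$. Summing over the points before $u_0$ gives at most $p^{n'}(u_{-n'},u_0)\leq C/N$, by Lemma \ref{lem:flat}. Summing over $u_0,\dots,u_{t-1}$ by Lemma \ref{lem:tube}, we find that these requirements are met, and that $J$ has shadow $y$, with conditional probability at most
\begin{equation*}
\frac CN\prod_{\alpha\in D\cap J}\frac1{|g'(y_\alpha)|}.
\end{equation*}
If $J$ begins an orbit, we condition just before the starting point is drawn. The same bound holds because $u_0$ is uniform. In both cases the conditioning takes place after the end of all earlier intervals of $S$. Multiplying the bounds in chronological order gives (\ref{leaders}).

Now let $Z\subset S$ be the set of indices which contribute a factor to $\prod_iw_{V_i}(y^i)$. The points $y_\alpha$, $\alpha\in Z$, are more than $H$ apart. For different intervals this is the definition of $w_{V_i}$, and within one interval it follows from (\ref{sep1}). Every shadow point is joined to the point of some leader by at most $L$ jumps of size less than $3h$. Since $6hL<H$, this defines an injection from $Z$ into the set of leaders which moves points by less than $H$. At most $k$ leaders are final, and $|g'|>1$. Hence
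\begin{equation*}
\prod_{\alpha\in D}\frac1{|g'(y_\alpha)|}\leq\Lambda^k(1+CH)^L\prod_{\alpha\in Z}\frac1{|g'(y_\alpha)|}.
\end{equation*}
As $HL\to0$ and $k\leq B$, the statement follows.
\end{proof}

\subsection{Summing over the shadows}

Put
\begin{equation*}
\tau=\Big\lfloor\frac{\eta\log N}{2\log\Lambda}\Big\rfloor,\qquad\gamma=\frac{\eta\log\lambda}{4\log\Lambda}.
\end{equation*}
Then $\Lambda^\tau\leq N^{\eta/2}$, and $\gamma$ does not depend on $B$. A \emph{long gap} of $y$ with respect to $V$ is a pair of consecutive contact times differing by more than $\tau$.

\begin{lemma}\label{lem:sum}
Let $|V|\leq L$ and $t\leq L$. The sum of $w_V(y)$ over the segments $y\in\Gamma_t$ of each of the following types is at most $N^{o(1)}$ times the stated factor.
\begin{center}
\begin{tabular}{lll}
type & condition on $y$ & factor\\ \hline
free & none & $1$\\
near & $\dist(y_s,V)\leq2\rho$ for some $s$ & $\rho$\\
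loop & $|y_t-y_s|\leq2\rho$ for some $s<t$ & $\rho$\\
merge & $\dist(y_t,V)\leq(3C_0+1)a$ & $a$\\
$G$ gaps & at least $G\geq1$ long gaps & $N^{-\gamma G}$
\end{tabular}
\end{center}
\end{lemma}

\begin{proof}
A segment without contact times has $w_V(y)=w(y)$ and cannot be of the last two types. For the first three types, the contribution of such segments is bounded by (\ref{D2}) and (\ref{D3}).

For the other segments we mark some contact times $s_1<\dots<s_e$. We let $s_1$ be the first one. If $s_j$ is not the last one, we let $s_{j+1}$ be the last contact time in $(s_j,s_j+\tau]$ when there is one, and the next contact time otherwise. Then $s_{j+2}>s_j+\tau$, so $e\leq2L/\tau+2$ is bounded independently of $N$. The long gaps are exactly the pairs $(s_j,s_{j+1})$ with $s_{j+1}-s_j>\tau$.

Fix the marks, and fix points $z_j\in V$ with $|y_{s_j}-z_j|\leq H$. There are $N^{o(1)}$ ways of doing so. We sum over the pieces of $y$ from left to right, each time keeping the right endpoint of the piece fixed.

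There is no contact time before $s_1$, so the first piece contributes at most $C$, by (\ref{D1}).

Suppose that $s_{j+1}-s_j\leq\tau$. Distinct preimages of $y_{s_{j+1}}$ under $g^{s_{j+1}-s_j}$ are at least $\Lambda^{-\tau}>2H$ apart. So at most one of them is within $H$ of $z_j$, and this piece contributes at most $1$.

Suppose that $s_{j+1}-s_j>\tau$. Then only the factor at time $s_j$ is missing from the weight of the piece. By (\ref{D1}) the piece contributes at most $C\Lambda(H+\lambda^{-\tau})\leq N^{-\gamma}$.

The last piece runs from $s_e$ to $t$. We include in it the factor $1/N$ and the sum over $y_t$. Again at most one factor is missing, and by (\ref{D2}) it contributes at most $CH\leq C\rho$. For the type merge we have $s_e=t$, and there are at most $CLNa$ choices of $y_t$, so it contributes at most $CLa$. Multiplying these bounds proves the lemma.
\end{proof}

We shall use the last two results together. Fix $S$, order its intervals, and assign a type to each $J_i$, relative to $V_i$. Summing in Proposition \ref{prop:closed} over $y^k$, then over $y^{k-1}$, and so on, we obtain
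\begin{equation}\label{product}
\PP(S\text{ is closed and its shadows have these types})\leq N^{o(1)}\prod_{i=1}^k\text{factor}(J_i).
\end{equation}
There are at most $TL$ choices for each interval, and boundedly many choices of the order and the types. Thus each interval of type near contributes $\delta N^{o(1)}$ to a union bound.

The next lemma shows that repeated contacts between the same two intervals are also unlikely, because they produce long gaps.

\begin{lemma}\label{lem:gaps}
Let $J\neq J'$ be intervals of a closed set, with shadows $y\in\Gamma_t$ and $z\in\Gamma_{t'}$, and let $V$ be the set of points of $z$. If $y$ has contact times in at least $Q$ different blocks, then it has at least $Q/2-2$ long gaps.
\end{lemma}

\begin{proof}
Select at least $Q/2$ contact times at mutual distance at least $n$. By (\ref{sep1}), there is at most one time $s_*<t$ with $|y_{s_*}-z_{t'}|\leq\rho/5$. Discard the last selected time, and also the selected time $s$ with $s_*\in[s,s+n)$ if there is one.

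Let $s$ be one of the remaining times. Then $s+n\leq t$, and
\begin{equation}\label{awayend}
|y_{s+i}-z_{t'}|>\rho/5\qquad(0\leq i<n).
\end{equation}
Choose $v$ with $|y_s-z_v|\leq H$. By (\ref{awayend}), $v<t'$. Put $d_i=|y_{s+i}-g^i(z_v)|$. By (\ref{sep2}) we have $d_0>a$, and as long as $d_i\leq\rho$ we have $\lambda d_i\leq d_{i+1}\leq\Lambda d_i$. Let $i_0$ be the first $i$ with $d_i>H$. Our choice of $n$ gives $i_0\leq n/4+1$ and $\tau\leq n/8$.

For $i<i_0+\tau$ we have $d_i\leq\Lambda^\tau H\leq\rho/10$. By (\ref{awayend}), it follows that $v+i<t'$ for all these $i$. If $i_0\leq i<i_0+\tau$, the distance from $y_{s+i}$ to $z_{v+i}$ lies in $(H,\rho/10]$. By (\ref{sep1}) and (\ref{awayend}), its distance to every other point of $z$ also exceeds $H$. So there are $\tau$ consecutive times without contact between $s$ and the next selected time, and hence a long gap.
\end{proof}

\subsection{The size of the clusters of returns}

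Call an index \emph{renewed} if it begins an orbit, or if it begins a block and the preceding block consists of fresh indices. The \emph{ancestry} $A(\alpha)$ of a visited index $\alpha$ is the smallest set containing $\alpha$ such that:
\begin{itemize}
\item if $\beta\in A(\alpha)$ is not fresh, then $\parent(\beta)\in A(\alpha)$;
\item if $\beta\in A(\alpha)$ is not renewed, then the index preceding $\beta$ is in $A(\alpha)$.
\end{itemize}
Its \emph{size} is the number of blocks it meets.

Let $A$ be a union of ancestries. It meets each block in an initial portion, and its intervals begin at renewed indices. Whenever the block preceding one of its intervals, in the same orbit, is met by $A$, we add the rest of that block. Only fresh indices are added, so the resulting set $\bar A$ is closed. It meets the same blocks as $A$.

A pair $\{\beta,\parent(\beta)\}$ will be called a \emph{link}. The intervals of $\overline{A(\alpha)}$ form a connected graph, in which two intervals are adjacent if they are joined by a link. By S1, a link can have both ends in one interval only if its later end is a stopping index.

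\begin{lemma}\label{lem:anc}
There is $K$, independent of $N$, such that with probability at least $1-N^{-5}$ every ancestry has size at most $K$.
\end{lemma}

\begin{proof}
Suppose that some ancestry has size greater than $K$, and let $\alpha$ be the first index with this property. The set $A(\alpha)$ is the union of $\{\alpha\}$ and at most two ancestries of earlier indices, so its size is at most $B=2K+1$. Let $S=\overline{A(\alpha)}$ and let $k$ be the number of its intervals. Put $k_0=\lceil2/\eta\rceil+1$.

\emph{Many intervals: $k\geq k_0$.} Order the intervals so that each one after the first is adjacent to an earlier one. The first is of type free and the others are of type near. By (\ref{product}) and a union bound, this case has probability at most
\begin{equation*}
N^{o(1)}T\delta^{k_0-1}\leq N^{-7+o(1)}.
\end{equation*}

\emph{Few intervals: $k<k_0$.} We claim that every block met by $S$, except possibly that of $\alpha$, contains an end of a link contained in $S$. Indeed, in the construction of $A(\alpha)$ such a block is first entered in one of two ways. It may be entered at a parent. Otherwise it is entered from the beginning of the next block, which is not renewed. In that case it contains an index which is not fresh, and it lies entirely in $A(\alpha)$.

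Each interval contains both ends of at most one link. So at least $K-2k_0$ blocks contain an end of a link between different intervals. Hence there are intervals $J\neq J'$ such that $J$ is linked to $J'$ in at least
\begin{equation*}
Q=(K-2k_0)/k_0^2
\end{equation*}
different blocks of $J$. List $J'$ first and $J$ second. By Lemma \ref{lem:gaps}, the shadow of $J$ has at least $Q/2-2$ long gaps. We give the type free to all the other intervals. By (\ref{product}), this case has probability at most
\begin{equation*}
N^{o(1)}T^{k_0}N^{-\gamma(Q/2-2)}.
\end{equation*}
Since $T\leq N$, and $\gamma$ and $k_0$ do not depend on $K$, this is at most $N^{-6}$ for a suitable $K$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:long}]
Fix $R$ of the orbits. We estimate the probability that they are all bad and that all ancestries have size at most $K$.

In each of these orbits we distinguish an index $\alpha$. It is the stopping index if there is one. Otherwise it is an index of the last block which is not fresh. Let $A$ be the union of the ancestries of the distinguished indices and of the partners of the stopping indices among them. Then $S=\bar A$ is closed and meets at most $B=2RK$ blocks. It has at least $R$ intervals, since it meets $R$ different orbits.

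Join two intervals of $S$ if they contain the two ends of a link, or a distinguished stopping index and its partner. Joined intervals have shadows which come within $2\rho$ of each other. Every connected component of this graph contains a distinguished index. We list the components one after the other. In a component with $k$ intervals we choose a distinguished index $\alpha$, and we call $J$ its interval. Note that a stopping index is final.

We now specify how the list of this component begins. Each subsequent interval is chosen to be joined to an earlier one, and has type near. In each case we compute the product of the factors in (\ref{product}) and of the number of choices for the intervals, omitting factors $N^{o(1)}$.

\begin{enumerate}
\item \emph{The index $\alpha$ is a stopping index and its partner is in $J$.} We begin with $J$, which has type loop. The product is $T^k\rho^k=\delta^k$.

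\item \emph{The partner is in another interval $J'$, and S2 holds.} We begin with $J'$, of type free, followed by $J$, of type merge. As $a\leq h^2\leq\rho^2$, the product is $T^ka\rho^{k-2}\leq\delta^k$.

\item \emph{The partner is in another interval $J'$, and S1 holds.} Here $k\geq2$. We begin with $J'$, of type free. Given $J'$, there are only $N^{o(1)}$ choices for $J$. The product is $T^{k-1}\rho^{k-1}=\delta^{k-1}$.

\item \emph{The index $\alpha$ is not a stopping index.} Its parent is then in another interval, so $k\geq2$. We begin with $J$, of type free. Since $J$ meets the last block of one of the $R$ fixed orbits, there are only $N^{o(1)}$ choices for it. The product is $\delta^{k-1}$.
\end{enumerate}

In every case the product is at most $\delta^{k/2}$. Multiplying over the components, we find that our event has probability at most $N^{o(1)}\delta^{R/2}$. We sum over the choices of the $R$ orbits and use Lemma \ref{lem:anc}. The probability of having at least $R$ bad orbits is at most
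\begin{equation*}
N^{-5}+N^{o(1)}\ell^R\delta^{R/2}\leq N^{-5}+N^{-\eta R+o(1)}\leq N^{-4}.
\end{equation*}
\end{proof}

\section{Application to prevalent expanding maps}\label{sec:app}

\subsection{A perturbation acting at all scales}

Given sequences $a_j$ and $h_j$, let $\psi_{j,k}$ be the partition of unity of width $h_j$, and put
\begin{equation*}
\xi=\sum_{j\geq1}\xi_j,\qquad\xi_j=a_j\sum_k\omega_{j,k}\psi_{j,k},
\end{equation*}
with all $\omega_{j,k}$ independent and uniform in $[-1,1]$. We have $\|\xi_j\|_{C^r}\leq C_ra_jh_j^{-r}$. If these bounds are summable, the law $\nu$ of $\xi$ is compactly supported in $C^r(\T,\mathbb R)$. If they are summable for every finite $r$, the same holds in $C^\infty$.

The sets of maps failing the conclusions of our theorems are Borel, because $f\mapsto f_N$ is Borel and $f\mapsto\mu_f$ is continuous by (\ref{stab}). So we must show, for every map $f_0$, that almost surely $f=f_0+\xi$ either is not expanding or satisfies the conclusion.

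If $f$ is expanding, then for some $j_0$ the partial sum $f_0+\sum_{j\leq j_0}\xi_j$ has the following property: all choices of the remaining coefficients give maps in one class $\CC$, for suitable $\lambda$ and $\Lambda$. There are countably many $j_0$. By Fubini's theorem we may therefore fix $j_0$ and such a partial sum, and regard only the remaining coefficients as random.

For $2^j\leq N<2^{j+1}$ with $j>j_0$, we condition on all levels other than $j$ and set
\begin{equation*}
g=f-\xi_j,\qquad a=a_j,\qquad h=h_j .
\end{equation*}
This is the setting of Section \ref{sec:pert}, and P1 holds. Our estimates are uniform in $g\in\CC$, so they remain valid after averaging over the other levels.

\medskip
\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Take
\begin{equation*}
a_j=2^{-j/2},\qquad h_j^{-1}=4\Big\lceil j\max_{N<2^{j+1}}m_N\Big\rceil^6 .
\end{equation*}
Then $h_j^{-1}=2^{o(j)}$. So $\sum_ja_jh_j^{-r}<\infty$ for every $r$, and P2 holds with $\eta=1/4$ for large $N$. Let $\ell=\lceil(\log N)^4\rceil$ and $n\leq m\leq m_N$. We have $\ell m^2h\leq C/(\log N)^2$. By Propositions \ref{prop:short} and \ref{prop:gen},
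\begin{equation*}
\Delta(\mu_{N,m},\mu_f)\leq C/\log N
\end{equation*}
except with probability $2N^{-4}$. There are at most $N$ values of $m$ to consider, and the Borel--Cantelli lemma concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Countable intersections of prevalent sets are prevalent, so it suffices to treat one value of $\varepsilon$. Put $\eta=\varepsilon/10$ and
\begin{equation*}
a_j=2^{-j(1-\eta)},\qquad h_j^{-1}=4\big\lceil2^{j(1-2\eta)/r}\big\rceil .
\end{equation*}
Then $a_jh_j^{-r}\leq C2^{-j\eta}$ is summable. For $2^j\leq N<2^{j+1}$ we have $N^{\eta-1}\leq a\leq2N^{\eta-1}$, and $h$ is comparable to $N^{-(1-2\eta)/r}$. Since $r\geq2$, condition P2 holds for large $N$.

Let $n\leq m\leq N^{1/r-9\eta}$. Then $h\leq CN^{-1/r+\eta}$ and
\begin{equation*}
\delta=\ell mhN^{2\eta}\leq CN^{-5\eta},
\end{equation*}
so P3 holds. By Propositions \ref{prop:long} and \ref{prop:gen},
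\begin{equation*}
\Delta(\mu_{N,m},\mu_f)\leq R/\ell+2\ell^{-1/4}+C\kappa\log N\leq N^{-\eta/5}
\end{equation*}
except with probability $2N^{-4}$. A union bound over $m$ and the Borel--Cantelli lemma give item 1.

For item 2 take $m=\lfloor N^{1/r-9\eta}\rfloor$, which exceeds $N^{1/r-\varepsilon}$ for large $N$. Let $W\subset E_N$ be the set of points whose first $m$ iterates are not distinct. An explored orbit starting in $W$ is stopped, at the latest when S2 applies at its first repetition. So, with probability at least $1-N^{-4}$, fewer than $R$ of the $\ell$ starting points are in $W$. Given $f$, these points are independent and uniform. Hoeffding's inequality then gives
\begin{equation*}
|W|/N\leq R/\ell+\ell^{-1/4}\leq N^{-\eta/5}
\end{equation*}
except with probability $2N^{-4}$. We conclude again by the Borel--Cantelli lemma.
\end{proof}

\subsection{Time averages and Baire generic maps}

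\begin{proof}[Proof of Corollary \ref{cor:avg}]
We may assume that $\int\varphi\,d\mu_f=0$. Fix $k$ and let $\varphi_k=\frac1k\sum_{s<k}\varphi\circ f^s$. For $s<k$, the distance between $f_N^s$ and $f^s$ tends to zero uniformly on $E_N$. Hence, uniformly in $x$,
\begin{equation*}
\frac1m\sum_{t<m}\varphi(f_N^t(x))=\frac1m\sum_{t<m}\varphi_k(f_N^t(x))+o(1).
\end{equation*}
The upper limit of the quantity in the statement is therefore at most
\begin{equation*}
\limsup_{N\to\infty}\frac1m\sum_{t<m}\int|\varphi_k|\,d\mu_{N,t}=\int|\varphi_k|\,d\mu_f .
\end{equation*}
For the equality we used the theorem when $t\geq C\log N$; the other times form a vanishing proportion. The right side tends to zero as $k\to\infty$, because $\mu_f$ is ergodic.
\end{proof}

\begin{remark}\label{rem:baire}
Let $r<\infty$. Let $U_k$ be the set of $f\in\mathcal E^r$ for which some $N\geq k$ has two properties: no value $f(x)$, $x\in E_N$, is an endpoint of a cell, and
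\begin{equation*}
\Delta(\mu_{N,m},\mu_f)<1/k\qquad\text{for all }(\log N)^2\leq m\leq N^{1/r-1/k}.
\end{equation*}
The first property makes $f_N$ locally constant in $f$, so $U_k$ is open by (\ref{stab}). Adding random constants shows that this property holds for all $N$ on a prevalent set. Thus $U_k$ is dense, by Theorem \ref{thm:main}. It follows that for a Baire generic $f\in\mathcal E^r$ there is a sequence of grids along which $\mu_{N,m}\to\mu_f$ uniformly for $(\log N)^2\leq m\leq N^{1/r-\varepsilon}$, for every $\varepsilon>0$.
\end{remark}

\begin{remark}
The exponent $1/r$ is the limit of the method. A perturbation bounded in $C^r$ has room for about $N^{1/r}$ disjoint bumps of height $1/N$, and a longer orbit would use all of them. For $r=2$ this number coincides with the birthday time $\sqrt N$. Reaching times close to $\sqrt N$ for smoother maps, or treating a given map, seems to require a different source of randomness.
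\end{remark}

\end{document}
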